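\documentclass[10pt]{article}
\usepackage{a4,amsmath,amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{remark}[teo]{Remark}
\newtheorem{proble}[teo]{Problem}
\numberwithin{equation}{section}

\newcommand{\mr}{\mathbb{R}}
\newcommand{\mc}{\mathbb{C}}
\newcommand{\mz}{\mathbb{Z}}
\newcommand{\mq}{\mathbb{Q}}
\newcommand{\md}{\mathbb{D}}
\newcommand{\h}{\hbar}
\newcommand{\eps}{\varepsilon}
\newcommand{\Li}{\mathrm{Li}}
\newcommand{\Fad}{\mathsf{E}}
\newcommand{\mm}{\mathfrak{m}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\fine}{\hfill$\Box$\medskip}

\title{Borel Summability of the Perturbative Quantum Hyperbolic Invariants of 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
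\noindent An ideal triangulation of a cusped hyperbolic 3-manifold determines a formal power series $\Phi(\h)$, built from the quantum dilogarithm. This series is a topological invariant. It is expected to give the all-order form of the volume conjecture, and to govern the perturbative expansion of Euclidean (2+1) gravity around the hyperbolic metric. We prove that $\Phi$ is resurgent and Borel summable for \emph{every} cusped hyperbolic 3-manifold, as conjectured by Garoufalidis and by Garoufalidis--Gu--Mari\~no. The same holds for the series attached to the other non-degenerate solutions of the gluing equations, to all roots of unity, and to arbitrary Nahm data. The singularities of the Borel transform lie on finitely many arithmetic progressions, given by limits of critical values of the dilogarithmic potential. The proof uses no steepest descent contours. We show that the series satisfies a linear recurrence in $1/\h$ whose coefficients \emph{converge}, because they are made of Taylor expansions of state integrals at $b=1$.
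\end{abstract}

\bigskip

\noindent\emph{Keywords: quantum dilogarithm, hyperbolic 3-manifolds, state integrals, resurgence.}

\section{Introduction}

In \cite{K1,K2} Kashaev proposed state sums for links in 3-manifolds, made of cyclic quantum dilogarithms, and predicted that they grow at the rate of the hyperbolic volume. Baseilhac and Benedetti \cite{BB} established their invariance, extended them to flat bundles, and set two aims. One is to recover the complex volume $Vol+iCS$ from their asymptotics (the \emph{$VCS$-conjecture}; see \cite{BBA} for recent progress). The other is to understand them as part of an exact solution of Euclidean (2+1) gravity with negative cosmological constant.

\smallskip

\noindent Both aims lead to the same formal object. Following \cite{Hi,DGLZ}, Dimofte and Garoufalidis \cite{DG1} associated to an ideally triangulated cusped hyperbolic 3-manifold $\mathcal F$ a power series $\Phi_{\mathcal F}(\h)$. Its topological invariance was proved in \cite{GSW}. For a knot complement, the refined $VCS$-conjecture says that Kashaev's invariant is asymptotic to $\Phi_{\mathcal F}(2\pi i/N)$, times an exponential, a power of $N$ and a constant. There is also a series $\Phi_{\mathcal F,\zeta}(\h)$ for each root of unity $\zeta$ \cite{DG2}. Its leading coefficient is a cyclic state sum, expected to be a version of the quantum hyperbolic invariants (see \cite{GY}).

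\smallskip

\noindent These series diverge in general, so one has to ask whether they define functions at all. Garoufalidis \cite{G} conjectured that the perturbative series of Chern--Simons theory are \emph{resurgent}. Garoufalidis, Gu and Mari\~no \cite{GGM} made this precise for hyperbolic knots: the series should be Borel summable, and the singularities of the Borel transform should form finitely many arithmetic progressions. For non-hyperbolic manifolds there are results for the trefoil \cite{CG} and for Seifert spaces \cite{AHLMSS}. In the hyperbolic case Fantini and Wheeler \cite{FW} proved the conjecture for the knots $4_1$ and $5_2$, whose state integrals are one-dimensional. As far as we know, the general case has remained open. The natural approach is Picard--Lefschetz theory \cite{W,KS}. In higher dimension it has to deal with branch loci, with non-isolated critical points and with critical points at infinity.

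\medskip

\noindent{\bf Notations.} The formal quantum dilogarithm is
$$\Psi(x;\h)=\exp\Big(\sum_{k\ge0}\frac{B_{2k}(1/2)}{(2k)!}\,\Li_{2-2k}(e^x)\,\h^{2k-1}\Big),$$
where $B_k$ is the Bernoulli polynomial. It is the expansion of $(q^{1/2}e^x;q)_\infty$ at $q=e^\h\to1$. A \emph{formal integral} is the stationary phase expansion at a given non-degenerate critical point, normalized by $\int\exp(\eta\cdot H\eta/2\h)\,d\eta=(\det H)^{-1/2}$. Formal integrals obey Fubini's theorem and the rule for changes of variables, including translations by multiples of $\h$.

\noindent A \emph{datum} consists of a rational symmetric $n\times n$ matrix $Q$, signs $\eps_1,\dots,\eps_n$, a vector $\nu\in\mc^n$, and a point $x^0\in\mc^n$ with all $e^{x^0_t}\ne1$. We require that the potential
$$\tfrac12\,x\cdot Qx+\sum_t\eps_t\Li_2(e^{x_t})$$
has at $x^0$ an invertible Hessian and a gradient $\mu\in2\pi i\,\mq^n$. The \emph{series of the datum} is the formal integral
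\begin{equation}\label{datum}
\int\exp\Big(\frac{\frac12x\cdot Qx-\mu\cdot x}{\h}-\nu\cdot x\Big)\prod_t\Psi(x_t;\h)^{\eps_t}\,dx
\end{equation}
at $x^0$, divided by its leading term. It lies in $1+\h\,\mc[[\h]]$.

\noindent The Borel transform of $\varphi=\sum a_k\h^k$ is $\hat\varphi(\xi)=\sum_{k\ge1}a_k\xi^{k-1}/(k-1)!$. Let $\Omega\subset\mc$ be a finite union of arithmetic progressions with real step. We say that $\varphi$ is \emph{$\Omega$-summable} if:

(i) $\hat\varphi$ converges near $0$;

(ii) $\hat\varphi$ continues analytically along every path that starts near $0$ and avoids $\Omega$;

(iii) $\hat\varphi$ grows at most exponentially in every closed sector that meets $\Omega\cup\mr$ only at $0$.

\noindent Conditions (i) and (ii) say that $\varphi$ is resurgent. By (iii), the Borel sum $a_0+\int_0^{e^{i\theta}\infty}e^{-\xi/\h}\hat\varphi(\xi)\,d\xi$ is a holomorphic function asymptotic to $\varphi$, for all directions $\theta$ outside a countable set that accumulates only at the real axis.

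\begin{teo}\label{t1}
Let $\mathcal F$ be any cusped hyperbolic 3-manifold. Then $\Phi_{\mathcal F}$, and $\Phi_{\mathcal F,\zeta}$ for every root of unity $\zeta$, are resurgent and Borel summable: each is $\Omega$-summable for some finite union $\Omega$ of arithmetic progressions with real step. The same is true of the series attached to any non-degenerate solution of the gluing and completeness equations of any ideal triangulation.
\end{teo}

\noindent This follows from a statement in which no 3-manifold appears.

\begin{teo}\label{t2}
The series of any datum is $\Omega$-summable, with
$$\Omega=\{V_0-V_\sigma+2\pi^2k\ :\ 1\le\sigma\le r,\ k\in\mz\}.$$
Here $V_0$ is, modulo $\pi^2\mq$, the critical value of the phase in (\ref{datum}), and $V_1,\dots,V_r$ are the limits of critical values described in Proposition \ref{gauge}.
\end{teo}

\begin{remark}{\rm
(1) Non-degeneracy is required only at the point where the series is defined. The other solutions of the equations may be degenerate or come in families, and the triangulation need not be geometric.

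(2) We do not prove the $VCS$-conjecture. Nor do we prove the finer predictions of \cite{GGM} on Stokes constants. The set $\Omega$ contains the singularities, but it may be larger than the set of differences of complex volumes of flat connections. See \S\ref{GR}.}
\end{remark}

\noindent Our plan is to show that the series satisfies a recurrence for the step $1/\h\mapsto1/\h+1/\pi i$ with convergent coefficients. In \S\ref{formal} we let the gluing equations depend on a parameter $u$. In \S\ref{integrals} we continue the corresponding state integrals meromorphically. In \S\ref{fact} we prove that their Taylor expansion at $b=1$, which converges, is a finite sum of products of two of the divergent series. Comparing two such factorizations gives the recurrence in \S\ref{level}. The case of interest is $u=0$, where this recurrence may have poles, and we remove them by an argument on lattices over a ring of germs in two variables. Theorem \ref{t2} is proved in \S\ref{borel} and Theorem \ref{t1} in \S\ref{specialize}. The facts we use on quantum dilogarithms are collected in \S\ref{App}.

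\smallskip

\noindent Several ideas come from earlier work. The state integrals are those of Hikami \cite{Hi} and Andersen--Kashaev \cite{AK}. Garoufalidis and Kashaev \cite{GK} evaluated one-dimensional state integrals at rational $b^2$, and Theorem \ref{factor} is a version of their formula in any dimension and to all orders in $b-1$. That state integrals should link the perturbative series at different values of $\h$ is the refined quantum modularity of Garoufalidis--Zagier \cite{GZ}, studied through $q$-difference equations in \cite{GW}. The counting argument in Proposition \ref{cont} is that of Wilf--Zeilberger \cite{WZ}. Lemma \ref{volterra} is classical in the theory of difference equations; see \cite{BFI}.

\section{Formal state integrals}\label{formal}

\subsection{Normal form}

Fix integers $n,d\ge1$, signs $\eps_t$, and an invertible symmetric integer matrix $R$ with even diagonal and rows $R_t$. Let $e_t$ be the standard basis of $\mz^n$. For $y\in\mc^n$ put $Y_t=e^{y_t}$, $z_t=Y_t^d$, and
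$$S(y)=\tfrac12\,y\cdot Ry+\sum_t\eps_t\Li_2(z_t).$$
The exponentiated gradient and the Hessian of $S$ are
$$U_t(Y)=Y^{R_t}(1-z_t)^{-d\eps_t},\qquad H(Y)=R+d^2\diag\Big(\frac{\eps_tz_t}{1-z_t}\Big).$$
Let $\mathcal X$ be the set of $Y$ with all $z_t\ne0,1$, and let $\mathcal Y=\{(Y,u)\in\mathcal X\times\mc^n: U(Y)=e^u\}$.

\noindent At a point of $\mathcal Y$, choose $y$ and branches of the dilogarithms. Then $\nabla S(y)=u+2\pi im$ with $m\in\mz^n$, and we put
$$V(Y,u)=S(y)-2\pi i\,m\cdot y .$$
This is well defined modulo $4\pi^2\mz$. Indeed, adding $2\pi il$ to $y$ adds $Rl$ to $m$ and $2\pi^2l\cdot Rl+4\pi^2m\cdot l$ to $V$. Changing the branch of $\Li_2(z_t)$ adds to $S$ an element of $4\pi^2\mz$ and an integer multiple of $2\pi i\,d\,y_t$, which is absorbed by $m$. With $D$ the Bloch--Wigner function, the identity $\Im\Li_2(z)=D(z)-\log|z|\arg(1-z)$ gives
\begin{equation}\label{ImV}
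\Im V=\sum_t\eps_tD(z_t)+\Re y\cdot\Im u .
\end{equation}
Where $\det H\ne0$, $Y$ is locally a holomorphic function of $u$, and we define the formal integral
$$I(u;\h)=\int\exp\Big(\frac{\frac12y\cdot Ry-(u+2\pi im)\cdot y}{\h}\Big)\prod_t\Psi(dy_t;\h)^{\eps_t}\,dy .$$
The critical value of its phase is $\Theta(u)=V-u\cdot y$, with $\nabla\Theta=-y$ and Hessian $-H^{-1}$. Replacing $u$ by $u+\nu\h$ inserts $e^{-\nu\cdot y}$ in the integrand. Hence
\begin{equation}\label{phi}
I(u+\nu\h;\h)=(\det H)^{-1/2}\,e^{\Theta(u)/\h}\,e^{-\nu\cdot y}\,\varphi(Y,\nu;\h),\qquad\varphi=1+O(\h).
\end{equation}
The coefficients of $\varphi$ are polynomials in $\nu$, in the $z_t/(1-z_t)$ and in the entries of $H^{-1}$.

\noindent Let $\mathcal R$ be the local ring of rational functions of $z$ that are regular at $z=0$, and $\mm$ its maximal ideal. As $R$ is invertible, $H^{-1}$ has entries in $\mathcal R$, and $\nabla_u=H^{-1}\nabla_y$ maps $\mathcal R$ into $\mm$. The coefficients of $\varphi(Y,0;\h)-1$ lie in $\mm$.

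\begin{lem}\label{normal}
The series of any datum equals $e^{c\h}\varphi(Y^0,\nu';\h)$, for some $R,\eps,d$, some $c\in\mq$, $\nu'\in\mc^n$, and some $Y^0$ with $U(Y^0)=1$ and $\det H(Y^0)\ne0$. The critical values of the two phases agree modulo $\pi^2\mq$.
\end{lem}

\noindent{\it Proof.} Use (\ref{inversion}) to write $\Psi(x_t)^{\eps_t}$ in terms of $\Psi(-x_t)^{-\eps_t}$. This replaces $Q_{tt}$ by $Q_{tt}-\eps_t$. After changing the sign of $x_t$ we have a new datum, whose series differs by a factor $e^{\pm\h/24}$ and whose critical value differs by an element of $\pi^2\mq$. The polynomial $\det(Q-\diag(\eps_ts_t))$ is non-zero and has degree one in each $s_t$, so it does not vanish on all of $\{0,1\}^n$. We may therefore assume that $Q$ is invertible. Now put $x=dy$ and $R=d^2Q$, with $d$ so divisible that $R$ has even integer entries and $d\mu\in2\pi i\,\mz^n$.\fine

\noindent Call a Laurent series $\sum a_k\h^k$ \emph{Gevrey} if $|a_k|\le C^{k+1}k!$ for $k\ge0$. This is condition (i) above. The next lemma is standard \cite{Sj}.

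\begin{lem}\label{gevrey}
The series $\varphi(Y,\nu;\h)$ is Gevrey, uniformly for $\nu$ in compact sets.
\end{lem}

\noindent{\it Proof.} The function $\Li_{2-2k}(e^x)$ is the $(2k-2)$-th derivative of $\Li_0(e^x)$, and $B_{2k}(1/2)/(2k)!$ is bounded. By Cauchy's inequalities, the logarithm of the amplitude is Gevrey uniformly on a polydisc around $y$. So is the amplitude itself. In holomorphic Morse coordinates write it, Jacobian included, as $\sum a_k\h^k$. The coefficient of $\h^j$ in the integral is a constant times $\sum_{k+l=j}(-1/2)^l(\nabla^2)^la_k(0)/l!$. This is at most $C^{j+1}\sum_{k+l=j} k!\,(2l)!/l!\le C_1^{j+1}j!$.\fine

\subsection{Difference equations}

Put $q=e^\h$, $q^{1/2}=e^{\h/2}$ and $\Pi_t(Y_t)=\prod_{l=0}^{d-1}(1-q^{l+1/2}Y_t^d)$. By (\ref{shift}), the translation $y\mapsto y+\h e_t$ multiplies the integrand of $I$ by
\begin{equation}\label{mult}
q^{R_{tt}/2}\,Y^{R_t}\,e^{-u_t}\,\Pi_t(Y_t)^{-\eps_t}.
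\end{equation}
For $j\in\mz^n$ define Laurent polynomials
$$r_{t,j}=\begin{cases}
Y^j\big(q^{-j_t}e^{u_t}\Pi_t(q^{-1}Y_t)-q^{R_{tt}/2}Y^{R_t}\big)&\text{if }\eps_t=1,\\
Y^j\big(q^{-j_t}e^{u_t}-q^{R_{tt}/2}Y^{R_t}\Pi_t(Y_t)\big)&\text{if }\eps_t=-1.
\end{cases}$$
A family $(a_j)_{j\in\mz^n}$ \emph{solves $\mathcal E(u,\h)$} if the linear form $Y^j\mapsto a_j$ kills all the $r_{t,j}$. By (\ref{mult}) and translation invariance, $a_j=I(u-j\h;\h)$ solves $\mathcal E(u,\h)$.

\smallskip

\noindent At $\h=0$ the $r_{t,j}$ span the ideal of the fibre $U^{-1}(e^u)$ in $\mc[Y^{\pm1}]$. The map $U$ is dominant, since $\det H\not\equiv0$. So for $e^u$ outside a proper algebraic subset the fibre consists of a fixed number $r\ge1$ of points, all with $\det H\neq0$. We call such $u$ \emph{generic}. On a ball of generic points the fibre is given by holomorphic branches $Y_\sigma(u)$, $1\le\sigma\le r$, with associated $V_\sigma$ and $I_\sigma$. Let $\mathcal M$ be the field of meromorphic functions on the ball.

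\begin{lem}\label{basis}
Let $u_*=u+O(\delta)$ and $\h_*=O(\delta)$ be power series in a variable $\delta$. Every solution of $\mathcal E(u_*,\h_*)$ with values in $\mathcal M[[\delta]]$ is a unique $\mathcal M[[\delta]]$-linear combination of the $r$ solutions
$$f_\sigma(j)=I_\sigma(u_*-j\h_*;\h_*)/I_\sigma(u_*;\h_*)=Y_\sigma^j+O(\delta).$$
\end{lem}

\noindent{\it Proof.} Modulo $\delta$, a solution is a linear form on the coordinate ring of the fibre, which is $\mathcal M^r$. So it is a unique combination of the evaluations $Y_\sigma^j$. Subtract the same combination of the $f_\sigma$, divide by $\delta$, and repeat.\fine

\section{State integrals}\label{integrals}

Let $\Fad_b$ be Faddeev's quantum dilogarithm (\S\ref{App}). Let $\md$ be the disc $|b-1|<1$, on which $\Re b>0$ and $\Re(1/b)>1/2$. Put
$$\h_1=2\pi i(b^2-1),\qquad \h_2=2\pi i(b^{-2}-1),\qquad F_b(x)=e^{-\pi i\,x\cdot Rx}\prod_t\Fad_b(dx_t)^{\eps_t}.$$
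Under the integral sign we write $Y_t=e^{2\pi bx_t}$ and $z_t=Y_t^d$. For a polynomial $g$ in the $z_t/(1-z_t)$, define
$$Z_g(u;b)=\int_{\mr^n+i\gamma}g(z)\,F_b(x)\,e^{iu\cdot x}\,dx,\qquad\gamma_t=\frac{\eps_t}{4d},$$
and write $Z$ when $g=1$. On the contour $F_b$ has no poles and $g$ is bounded. Put $p=2\pi R\gamma-\Im u$. At $x=v+i\gamma$ the integrand is
$$O\Big(\exp\sum_t\big(p_tv_t-\tfrac{\pi d}2\max(v_t,0)\big)\Big),$$
locally uniformly in $(u,b)$. So $Z_g$ is holomorphic on $\mathcal T\times\md$, where $\mathcal T$ is the tube defined by $0<p_t<\pi d/2$.

\noindent Inserting $Y^j$ amounts to replacing $u$ by $u-2\pi ibj$. We denote this operator by $T_b^j$, and we put
$$Z^{jk}(u;b)=Z(u-2\pi ibj-2\pi ik/b;\,b),\qquad j,k\in\mz^n .$$
Near $b=1$ these translations leave the tube, so we need a continuation.

\begin{prop}\label{cont}
The function $Z_g$ extends meromorphically to $\mc^n\times\md$. Moreover:

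(a) if $g=g_1/g_2$ with $g_1,g_2$ polynomials in $z$, then $g_2(T_b)Z_g=g_1(T_b)Z$;

(b) for $b$ near $1$, the family $Z^{jk}$ solves $\mathcal E(bu,\h_1)$ in $j$ and $\mathcal E(u/b,\h_2)$ in $k$.
\end{prop}

\noindent{\it Proof.} We first work with $b$ near a small positive number and $u$ in a smaller tube $\mathcal T'$. Then any fixed number of the operations $T_b^{\pm e_t}$, and of translations of the contour by $\pm ibe_t$, can be made without losing convergence or crossing a pole.

By (\ref{fadshift}) and the evenness of $R_{tt}$, the translation $x\mapsto x+ibe_t$ multiplies $F_b(x)e^{iu\cdot x}$ by (\ref{mult}), with $(u,\h)$ replaced by $(bu,\h_1)$. Fix $t$ and an integer $L$, and consider the $(L+1)^{n+1}$ functions
$$Y_t^l\,\frac{(gF_b)(x+ibk)}{F_b(x)},\qquad 0\le l\le L,\quad k\in\{0,\dots,L\}^n .$$
They are rational in $Y$ over $\mc(q^{1/2})$, where $q^{1/2}=e^{\h_1/2}$. They have a common denominator, and their numerators have degree $O(L)$ in each variable. So they lie in a space of dimension $O(L^n)$. For a large $L$, independent of $b$, they satisfy a non-trivial linear relation with coefficients $c_{l,k}\in\mc[q^{1/2}]$. Multiply it by $F_b(x)e^{iu\cdot x}$, integrate, and translate the contours. We obtain the non-trivial recurrence
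$$\sum_{l=0}^L\Big(\sum_kc_{l,k}\,q^{-lk_t}\,e^{b\,u\cdot k}\Big)\,Z_g(u-2\pi ible_t;b)=0 .$$
Choose a small disc $\md_0\subset\md$ on which these $n$ recurrences hold and $L|b|$ is small compared with the width of $\mathcal T'$. They continue $Z_g$ meromorphically, one coordinate at a time, to $\mc^n\times\md_0$.

Thus $Z_g$ is meromorphic on $(\mathcal T'\times\md)\cup(\mc^n\times\md_0)$. The envelope of holomorphy of this domain is $\mc^n\times\md$. Indeed, by Hartogs' theorem, the (regularized) logarithm of the radius of convergence in $u$ of a holomorphic function is superharmonic in $b$, and here it is infinite on $\md_0$. By the theorem of Levi and Oka, every meromorphic function on a domain of $\mc^{n+1}$ extends to its envelope of holomorphy \cite{KaS}. This gives the continuation.

The identity (a), and each equation of $\mathcal E(bu,\h_1)$ for the family $T_b^jZ$, hold for small $b$ by direct integration. So they hold everywhere. Replacing $u$ by $u-2\pi ik/b$ does not change $e^{bu}$, which proves the first half of (b). The second half follows from $Z(u;b)=Z(u;1/b)$.\fine

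\noindent The polar set of $Z_g$ does not contain the hypersurface $b=1$. So, with $b=e^\delta$, each $Z^{jk}$ has a Taylor series in $\delta$ whose coefficients are meromorphic on $\mc^n$.

\section{The factorization at $b=1$}\label{fact}

For $l=0,1,2$ the number $2\pi i\,(b^l/\h_1+b^{-l}/\h_2)$ equals $-1,0,1$ respectively. Taylor's formula then gives, for any holomorphic $f$,
\begin{equation}\label{taylor}
\frac{f(bu)}{\h_1}+\frac{f(u/b)}{\h_2}=\frac{u\cdot\nabla f(u)-f(u)}{2\pi i}+\sum_{l\ge3}\kappa_l(\delta)\,f^{(l)}(u)(u,\dots,u),
\end{equation}
with $\kappa_l=O(\delta^{l-1})$. Define
$$P^{jk}=I(bu-j\h_1;\h_1)\,I(u/b-k\h_2;\h_2),\qquad P=P^{00},$$
with the same choices of branches in both factors. Apply (\ref{taylor}) to $\Theta$. The poles in $\delta$ cancel, and
\begin{equation}\label{P}
P=P_0\Big(1+\sum_{l\ge1}p_l\,\delta^l\Big),\qquad P_0=\frac{e^{-V/2\pi i}}{\det H},\qquad p_l\in\mm[u].
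\end{equation}
So $P$ does not depend on the choices, and its coefficients are functions on the part of $\mathcal Y$ where $\det H\ne0$.

\noindent Replace $u$ by $u-2\pi ibj-2\pi ik/b$ in $P$. The two arguments of $I$ become those of $P^{jk}$, minus $2\pi i(j+k)$, and this last term is absorbed by $m$. Hence, on each branch,
\begin{equation}\label{Pshift}
P^{jk}_\sigma(u)=P_\sigma(u-2\pi ibj-2\pi ik/b).
\end{equation}
In particular $P_0(Y,u-2\pi ij)=Y^jP_0(Y,u)$.

\begin{teo}\label{factor}
There is a constant $c_0\ne0$ such that, for generic $u$ and all $j,k$, the Taylor series of $Z^{jk}$ at $b=1$ is
$$Z^{jk}=c_0\sum_{\sigma=1}^rI_\sigma(bu-j\h_1;\h_1)\;I_\sigma(u/b-k\h_2;\h_2).$$
\end{teo}

\noindent{\it Proof.} We first obtain the formula with a formal series $c(\delta)$ in place of $c_0$. Then we show that this series is constant. The second step is essential, since a divergent $c(\delta)$ would spoil the recurrence of \S\ref{level}.

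\medskip

\noindent{\bf The formula up to a scalar series.} Let $f_\sigma$ and $f'_\sigma$ be the solutions of Lemma \ref{basis} for $(bu,\h_1)$ and $(u/b,\h_2)$. By Proposition \ref{cont}(b) and that lemma, used in $j$ and then in $k$,
$$Z^{jk}=\sum_{\sigma,\rho}C_{\sigma\rho}\,f_\sigma(j)\,f'_\rho(k)$$
for unique $C_{\sigma\rho}\in\mathcal M[[\delta]]$. Put $\eta=-2\pi i(b-1/b)=-4\pi i\delta+O(\delta^3)$. By definition,
$$Z^{j+e_t,\,k}(u)=Z^{j,\,k+e_t}(u+\eta e_t).$$
The translation by $\eta e_t$ changes $bu$ by $-\h_1e_t$ and $u/b$ by $\h_2e_t$. So it turns $f_\sigma(j)$ into $f_\sigma(j+e_t)/f_\sigma(e_t)$, and $f'_\rho(k+e_t)$ into $f'_\rho(k)/f'_\rho(-e_t)$. By uniqueness,
\begin{equation}\label{C}
C_{\sigma\rho}(u+\eta e_t)=f_\sigma(e_t)\,f'_\rho(-e_t)\,C_{\sigma\rho}(u).
\end{equation}
The multiplier is $Y_{\sigma,t}/Y_{\rho,t}+O(\delta)$. If $\sigma\ne\rho$, it differs from $1$ modulo $\delta$ for some $t$, so $C_{\sigma\rho}=0$.

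For $\sigma=\rho$, the series $P_\sigma$ also satisfies (\ref{C}). So $c_\sigma=C_{\sigma\sigma}/P_\sigma$ is invariant under all the translations by $\eta e_t$. If $c_\sigma$ had a first non-constant coefficient, of order $l$, then the terms of order $l+1$ in this invariance would show that its gradient vanishes. Hence $c_\sigma\in\mc[[\delta]]$.

The $c_\sigma$ form a locally constant function on the generic part of $\mathcal Y$. By (\ref{Pshift}) and uniqueness, it is invariant under $u\mapsto u-2\pi ie_t$. So it descends to a Zariski open subset of $\mathcal X$, which is connected. We get a single series $c=\sum c_l\delta^l$ with
$$Z^{jk}=c(\delta)\sum_\sigma P_\sigma^{jk}.$$
Finally $c_0\ne0$, because on $\mathcal T$ the function $Z(\cdot\,;1)$ is the Fourier transform of a non-zero integrable function.

\medskip

\noindent{\bf The scalar series is constant.} Write $Z=\sum_lZ^{[l]}\delta^l$ and fix $l\ge1$. By Lemma \ref{derivative}, the coefficient of $\delta^l$ in $F_b/F_1$ is a finite sum $\sum_\alpha x^\alpha g_\alpha(z)$. Here $z_t=e^{2\pi dx_t}$, and the $g_\alpha$ are polynomials in the $z_t/(1-z_t)$ \emph{without constant term}. In particular $g_\alpha\in\mm$. On $\mathcal T$, and hence everywhere,
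$$Z^{[l]}=\sum_\alpha(-i\nabla_u)^\alpha Z_{g_\alpha}(\cdot\,;1).$$
Let $\Delta$ be a power of $\prod_t(1-z_t)$ that clears the denominators of all the $g_\alpha$, and write $T$ for $T_b$ at $b=1$. By Proposition \ref{cont}(a),
\begin{equation}\label{heat}
\Delta(T)Z^{[l]}=\sum_\alpha(-i\nabla_u)^\alpha(\Delta g_\alpha)(T)Z^{[0]},\qquad Z^{[0]}=c_0\sum_\sigma P_0(Y_\sigma,u).
\end{equation}
Consider the function on $\mathcal Y$
$$N=\big(\text{coefficient of $\delta^l$ in }cP\big)-c_0\sum_\alpha(-i\nabla_u)^\alpha(g_\alpha P_0).$$
Since $\nabla_uV=H^{-1}u$, the space $P_0\cdot\mm[u]$ is stable under $\nabla_u$. With (\ref{P}) this gives
$$N=P_0\cdot(c_l+N_1),\qquad N_1\in\mm[u].$$
As $T^jP_0=Y^jP_0$, equation (\ref{heat}) says that $\sum_\sigma(\Delta(T)N)(Y_\sigma,u)=0$ for generic $u$.

Now replace $u$ by $u-2\pi ij$ and regard each term as a function of $j\in\mz^n$. The term of index $\sigma$ is $Y_\sigma^j$ times a polynomial in $j$. The points $Y_\sigma$ are distinct, so each term vanishes. The operator $\Delta(T)$ is injective on such functions of $j$, because $\Delta(Y_\sigma)\ne0$. So $N(Y_\sigma,u-2\pi ij)=0$ for all $j$. Thus the polynomial $c_l+N_1$ vanishes on a coset of $2\pi i\,\mz^n$, for every generic $Y$. It is therefore zero in $\mathcal R[u]$, and reducing modulo $\mm$ gives $c_l=0$.\fine

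\section{The recurrence in $1/\h$}\label{level}

\subsection{Generic parameters}

Choose $J\subset\mz^n$ with $r$ elements and $0\in J$, such that the matrix $M_0=(Y_\sigma^j)_{j\in J,\sigma}$ is invertible for $u$ outside a proper analytic subset. Put
$$M(u,\h)=\big(I_\sigma(u-j\h;\h)\big)_{j\in J,\,\sigma},\qquad (u',\h')=\frac{(u,\h)}{1+\h/\pi i}.$$
Thus $1/\h'=1/\h+1/\pi i$ and $u'/\h'=u/\h$. The column $\sigma$ of $M$ is the symbol $e^{\Theta_\sigma/\h}$ times a formal series. The identities below are read after cancelling these symbols, using that
$$\exp\big(\Theta(u')/\h'-\Theta(u)/\h\big)=e^{V/\pi i}\,(1+O(\h))$$
is a formal power series.

\begin{prop}\label{rec}
There are matrices $A(u,\h)$ and $G_a(u,\h)$, $a\in\mz^n$, meromorphic near $\mc^n\times\{0\}$, whose Taylor series in $\h$ satisfy
$$M(u',\h')=A(u,\h)\,M(u,\h),\qquad M(u-a\h,\h)=G_a(u,\h)\,M(u,\h).$$
Each of them is holomorphic and invertible at $(u,0)$ for $u$ outside a proper analytic subset. There the eigenvalues of $A(u,0)$ are the numbers $e^{V_\sigma(u)/\pi i}$. Moreover
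\begin{equation}\label{commute}
A(u-a\h,\h)\,G_a(u,\h)=G_a(u',\h')\,A(u,\h).
\end{equation}
\end{prop}

\noindent{\it Proof.} Put $(u'',\h'')=(u,\h)/(1+\h/2\pi i)$, and take $b^2=1+\h/2\pi i$. Then $\h_1=\h$ and $\h_2=-\h''$. By Theorem \ref{factor} at the point $u/b$, the matrix
$$W_+=M(u,\h)\,M(u'',-\h'')^{\top}$$
is the Taylor series of a meromorphic matrix. Its value at $\h=0$ is $M_0\diag\big(P_0(Y_\sigma,u)\big)M_0^\top$, which is generically invertible.

Replacing $(R,\eps)$ by $(-R,-\eps)$ replaces $I(u;\h)$ by a constant multiple of $I(-u;-\h)$, since $\Psi(x;-\h)=\Psi(x;\h)^{-1}$. Apply Theorem \ref{factor} to these opposite data, with $b^2=1-\h'/2\pi i$, at the point $-u'/b$. Now $-\h_1=\h'$, $-\h_2=-\h''$ and $u'/b^2=u''$. So
$$W_-=M(u',\h')\,M(u'',-\h'')^{\top}$$
is also the Taylor series of a meromorphic matrix. The second factor is the same as in $W_+$, and we take $A=W_-W_+^{-1}$. Its value at $\h=0$ is $M_0\diag(e^{V_\sigma/\pi i})M_0^{-1}$.

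In the same way, $M(u-a\h,\h)M(u'',-\h'')^\top$ is meromorphic, by Theorem \ref{factor} with $j\in J+a$. Multiplying it by $W_+^{-1}$ gives $G_a$, whose value at $\h=0$ is $M_0\diag(Y_\sigma^a)M_0^{-1}$. Finally, both sides of (\ref{commute}) send $M(u,\h)$ to $M(u'-a\h',\h')$.\fine

\subsection{Regularity at $u=0$}

Our series live at $u=\nu\h$, where the recurrence closes up. But $u=0$ need not be generic. Branches $Y_\sigma(u)$ may collide or leave $\mathcal X$ as $u\to0$, and $A$ may have poles through the origin. We show that a change of basis removes these poles.

\smallskip

\noindent Choose $a\in\mz^n$ such that, for small $s\ne0$, the point $sa$ is generic, $M_0(sa)$ is invertible, and $A,G_{e_1},\dots,G_{e_n}$ are holomorphic and invertible at $(sa,0)$. This is possible because $\mz^n$ is Zariski dense, so it is not contained in the tangent cone of an analytic hypersurface. The matrix $G_a$ is a product of translates of the $G_{e_t}^{\pm1}$, so it has the same property.

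\noindent Fix $\nu\in\mc^n$ and restrict to the plane $u=\nu\h+sa$. Let $\mathcal O=\mc\{s,\h\}$ be the ring of convergent germs and $K$ its field of fractions. The restrictions of $A$ and $G_a$ are matrices $A,G\in GL_r(K)$. The maps $(u,\h)\mapsto(u-a\h,\h)$ and $(u,\h)\mapsto(u',\h')$ restrict to the commuting automorphisms
$$\alpha(s,\h)=(s-\h,\h),\qquad\beta(s,\h)=\frac{(s,\h)}{1+\h/\pi i}.$$
In the coordinates $w=s/\h$ and $1/\h$, they are the translations by $(-1,0)$ and $(0,1/\pi i)$.

\begin{prop}\label{gauge}
There is $B\in GL_r(K)$ such that $\widetilde A=(B\circ\beta)\,A\,B^{-1}$ belongs to $GL_r(\mathcal O)$. The limits
$$V_\sigma=\lim_{s\to0^+}V_\sigma(sa)\pmod{2\pi^2\mz},\qquad 1\le\sigma\le r,$$
exist, and the eigenvalues of $\widetilde A(0,0)$ are the numbers $e^{V_\sigma/\pi i}$.
\end{prop}

\noindent{\it Proof.} By a \emph{curve} we mean an irreducible germ of curve at the origin, that is, a height one prime of $\mathcal O$. A \emph{line} is a curve $w=\text{const}$. The maps $\alpha,\beta$ act on curves by pull-back. They permute the lines and fix the curve $\{\h=0\}$, and $\beta$ fixes each line.

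\smallskip

\noindent{\bf Periodic curves.} Suppose that $C\ne\{\h=0\}$ is fixed by $\alpha^l\beta^k$, with $(l,k)\ne(0,0)$. We claim that $C$ is a line and $l=0$. The curve $C$ is the graph of a Puiseux series $w(\h)=o(1/\h)$. After passing to a power of $\alpha^l\beta^k$, this series changes by $-l$ when $1/\h$ is increased by $k/\pi i$. So $k\ne0$, and $w+l\pi i/(k\h)$ is a Puiseux series that is periodic in $1/\h$, hence constant. The growth condition forces $l=0$, and the claim follows. In particular, the $\alpha$-orbit of every curve $C\neq\{\h=0\}$ is infinite.

\smallskip

\noindent{\bf Two families of lattices.} On row vectors $v\in K^r$ put
$$\hat\alpha v=(v\circ\alpha)\,G,\qquad\hat\beta v=(v\circ\beta)\,A .$$
These semilinear bijections commute, by (\ref{commute}). For a curve $C$, let $\Lambda_C=\mathcal O_C^r$ be the standard lattice over the local ring $\mathcal O_C$. We have
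$$\hat\alpha\Lambda_C=\Lambda_{\alpha C},\qquad\hat\beta\Lambda_C=\Lambda_{\beta C}$$
for all but finitely many $C$, which we call \emph{exceptional}. The curve $\{\h=0\}$ is not exceptional, by the choice of $a$. For any other $C$, the lattices
$$\Lambda_C^{\pm}=\hat\alpha^{\mp k}\Lambda_{\alpha^{\pm k}C}$$
do not depend on $k$ once $k$ is large. They satisfy $\hat\alpha\Lambda^\pm_C=\Lambda^\pm_{\alpha C}$. Since $\alpha^{\pm k}C$ is not exceptional for large $k$, they also satisfy $\hat\beta\Lambda_C^\pm=\Lambda^\pm_{\beta C}$.

So the set of curves with $\Lambda_C^+\ne\Lambda_C^-$ is stable under $\alpha$ and $\beta$. It is a finite union of $\alpha$-orbits, since each of its orbits contains an exceptional curve. Each curve in it is therefore fixed by some $\alpha^l\beta^k$ with $k>0$, and so is a line.

\smallskip

\noindent{\bf An invariant lattice.} Put $\Lambda'_C=\Lambda_C$ if $C$ is $\{\h=0\}$ or a non-exceptional line, and $\Lambda'_C=\Lambda^+_C$ otherwise. Then $\hat\beta\Lambda'_C=\Lambda'_{\beta C}$ for every $C$.

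Moreover $\Lambda'_C=\Lambda_C$ for all but finitely many $C$. This is clear for lines and for orbits without exceptional curves. On each of the finitely many remaining orbits we have $\Lambda^+=\Lambda^-$. The first is standard towards one end of the orbit, and the second is standard towards the other.

Hence $\Lambda'=\bigcap_C\Lambda'_C$ is a finitely generated reflexive $\mathcal O$-module with localizations $\Lambda'_C$ \cite[Ch.~VII, \S4]{Bou}. It is free, because $\mathcal O$ is a regular local ring of dimension two. It satisfies $\hat\beta\Lambda'=\Lambda'$. If the rows of $B$ form a basis of $\Lambda'$, then $\widetilde A\in GL_r(\mathcal O)$.

\smallskip

\noindent We did not change the lattice along $\{\h=0\}$, and $\beta$ fixes this curve pointwise. So for small $s\ne0$ the matrix $\widetilde A(s,0)$ is conjugate to $A(sa,0)$, whose eigenvalues are the $e^{V_\sigma(sa)/\pi i}$. These converge to the eigenvalues of the invertible matrix $\widetilde A(0,0)$.\fine

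\begin{remark}\label{limits}{\rm If the branch $Y_\sigma(sa)$ converges in $\mathcal X$, then $V_\sigma$ is the critical value at a solution of $U(Y)=1$. In all cases $Y_\sigma(sa)$ is algebraic in $e^s$, so $\Re y=O(\log(1/s))$. By (\ref{ImV}), $\Im V_\sigma=\lim\sum_t\eps_tD(z_t)$ is then a limit of algebraic volumes of $n$ ideal tetrahedra.}
\end{remark}

\section{Borel summability}\label{borel}

We call a Laurent series $\Omega$-summable if its power series part is. Such series form a module over the convergent Laurent series. Indeed, multiplication by $1/\h$ differentiates the Borel transform. Multiplication by a convergent series without constant term convolves it with an entire function of exponential type.

\begin{lem}\label{volterra}
Let $C(\h)$ be a matrix, holomorphic and invertible at $0$. Let $X$ be a vector of Gevrey Laurent series with $X(\h')=C(\h)X(\h)$. Then the entries of $X$ are $\Omega$-summable, where $\Omega$ is the set of $\xi$ such that $e^{-\xi/\pi i}$ is an eigenvalue of $C(0)$.
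\end{lem}

\noindent{\it Proof.} Multiplying $X$ by a power of $\h$ does not change $C(0)$, so we may assume that $X=O(\h)$. The Borel transform $\hat C$ of $C-C(0)$ is entire of exponential type, and near $0$
$$\big(e^{-\xi/\pi i}-C(0)\big)\hat X(\xi)=\int_0^\xi\hat C(\xi-\eta)\,\hat X(\eta)\,d\eta .$$
Take a path that starts at a point $\xi_0$ near $0$ and avoids $\Omega$. The integral over $[0,\xi_0]$ is a known entire function of $\xi$, and the matrix on the left is invertible along the path. So this is a linear Volterra equation with holomorphic kernel. Successive approximation continues $\hat X$ along the path.

Now take a closed sector that meets $\Omega\cup\mr$ only at $0$. At infinity in this sector, $|e^{-\xi/\pi i}|=e^{-\Im\xi/\pi}$ tends to $0$ or to $\infty$. As $C(0)$ is invertible, $(e^{-\xi/\pi i}-C(0))^{-1}$ is bounded there away from the origin. Gronwall's inequality along rays gives the exponential bound.\fine

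\noindent{\it Proof of Theorem \ref{t2}.} By Lemma \ref{normal} it is enough to treat $\varphi(Y^0,\nu;\h)$, where $U(Y^0)=1$ and $\det H(Y^0)\ne0$. Put $V_0=V(Y^0,0)$.

The point $Y^0$ lies on a branch that is holomorphic near $u=0$. Take the corresponding column in the first identity of Proposition \ref{rec}, and clear the denominator of $A$ at the origin. We may choose this denominator non-zero at the points $(sa,0)$ with $s\neq0$ small. The result is an identity between formal series in $\h$ whose coefficients are holomorphic near $u=0$. So we may substitute $u=(\nu+wa)\h$, that is $s=w\h$. By (\ref{phi}), the vector
$$X(w,\h)=\big((Y^0)^j\,\varphi(Y^0,\nu+wa-j;\h)\big)_{j\in J}$$
satisfies
$$e^{V_0/\pi i}\,X(w,\h')=A\,X(w,\h).$$
We read this in $\mc((\h))((w))$. In this field the elements of $K$ are series in $w$ whose coefficients are convergent Laurent series in $\h$.

Write $BX=\sum_{l\ge l_0}X_l(\h)\,w^l$. By Lemma \ref{gevrey} and Cauchy's inequalities in $w$, each $X_l$ is Gevrey. By Proposition \ref{gauge},
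$$e^{V_0/\pi i}\,(BX)(w,\h')=\widetilde A(w\h,\h)\,(BX)(w,\h).$$
Hence, for any $l_1$, the vector $(X_{l_0},\dots,X_{l_1})$ satisfies a system as in Lemma \ref{volterra}. Its matrix at $\h=0$ is block diagonal, with blocks $e^{-V_0/\pi i}\widetilde A(0,0)$. So every $X_l$ is $\Omega$-summable, where $\Omega$ is the set of $\xi$ with
$$e^{-\xi/\pi i}=e^{(V_\sigma-V_0)/\pi i}\quad\text{for some }\sigma .$$
This is the set in the theorem.

Finally $X(0,\h)$ is the coefficient of $w^0$ in $B^{-1}(BX)$. It is a finite combination of the $X_l$ with convergent coefficients, so it is $\Omega$-summable. Its entry of index $j=0$ is $\varphi(Y^0,\nu;\h)$.\fine

\section{Specializations}\label{specialize}

The first two paragraphs below prove Theorem \ref{t1}.

\medskip

\noindent{\bf Cusped manifolds.} The series of \cite{DG1,GSW} is defined from the gluing and completeness equations in the form of Neumann and Zagier \cite{NZ},
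$$\mathbf A\log z+\mathbf B\log(1-1/z)\in\pi i\,\mz^n .$$
Here $\mathbf A\mathbf B^\top$ is symmetric, and the quad types are chosen so that $\mathbf B$ is invertible. A solution $z$ is called non-degenerate if $-\mathbf B^{-1}\mathbf A+\diag(1/(1-z_t))$ is invertible. The invariant $\Phi_{\mathcal F}$ is the series of such a solution representing the complete structure \cite{GSW}.

Put $Q=1-\mathbf B^{-1}\mathbf A$, $\eps_t=1$ and $x^0=\log z$. The equations give $Q\log z-\log(1-z)\in\pi i\,\mq^n$, and the Hessian of the potential is the matrix just displayed. So we have a datum for every $\nu$. By definition, the perturbative series is the normalized formal integral of this Gaussian, a linear exponential, and the expansions of the $(e^{x_t};q)_\infty^{\pm1}$, multiplied by a factor $e^{c\h}$. The sign depends on the convention for $\h$. Translating each $x_t$ by $\pm\h/2$ turns the products into $\Psi$'s, and changes only $\nu$ and $c$. So the series is $e^{c\h}\varphi(\pm\h)$, with $\varphi$ the series of a datum, and Theorem \ref{t2} applies.

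\medskip

\noindent{\bf Roots of unity.} The series $\Phi_{\mathcal F,\zeta}$ of \cite{DG2} is a finite linear combination of normalized formal integrals of the same kind. The difference is that each $\Psi(x_t)$ is replaced by a finite product of factors
$$\Psi(x_t+2\pi i\rho+\kappa\h),\qquad\rho,\kappa\in\mq .$$
The quadratic form is still rational, the Hessian is still invertible, and the gradient still lies in $2\pi i\,\mq^n$.

Any such integral reduces to a datum. For each $t$, translate $x_t$ so that one of its factors becomes $\Psi(x_t)$. Rewrite each of the other factors by Lemma \ref{euler}, with a new variable $p$. Now every variable carries exactly one factor $\Psi^{\pm1}$. The quadratic form is rational. The new linear terms contribute elements of $2\pi i\,\mq$ to $\mu$ and constants to $\nu$. The Hessian is invertible, because the Hessian in the variables $p$ is invertible and its Schur complement is the original one. By Fubini's theorem, the normalized integral is $e^{c\h}$ times the series of a datum. Theorem \ref{t2} applies again.

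\medskip

\noindent{\bf Nahm sums.} Let $Q$ be rational and positive definite. The radial expansion as $q\to1$ of $\sum_kq^{k\cdot Qk/2+\ell\cdot k}/\prod_t(q;q)_{k_t}$ was computed in \cite{VZ}. Up to elementary factors, it is the series of the datum given by the solution of $1-z=z^Q$ in $(0,1)^n$. So these expansions are resurgent and Borel summable as well.

\section{Speculations on the $VCS$-conjecture and on (2+1) gravity}\label{GR}

Nothing in this section is used above, and the problems stated in it are left open.

\smallskip

\noindent Theorem \ref{t1} turns the asymptotic series of the refined $VCS$-conjecture into holomorphic functions, one for each admissible direction. In the language of \cite[\S7]{BB}, the perturbative expansion around the hyperbolic metric determines non-perturbative partition functions, with no further data. Proposition \ref{rec} describes how they depend on the level.

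\smallskip

\noindent To go further one has to understand the numbers $V_\sigma$. Some of them come from solutions of the gluing equations. These are complex volumes of flat connections, and volume rigidity bounds their imaginary parts by $Vol(\mathcal F)$. The others are of two kinds. The normal form of Lemma \ref{normal} adds solutions of the gluing equations twisted by roots of unity. Also, some branches may leave $\mathcal X$ as $u\to0$, when a number of tetrahedra degenerate. Volume rigidity says nothing about either kind. We expect that they produce no singularity beyond those predicted in \cite{GGM}.

\begin{proble}{\rm Show that every singularity of the Borel transform of $\Phi_{\mathcal F}$ is a difference of complex volumes of flat connections on $\mathcal F$. Deduce that a suitable Borel sum of $\Phi_{\mathcal F}$ is the Andersen--Kashaev state integral.}
\end{proble}

\noindent The series attached to the trivial connection, which is the background of the original state sums of \cite{K1,BB}, does not come from a non-degenerate solution and is not covered by our theorem.

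\begin{proble}{\rm Extend Theorem \ref{t1} to that series, and express the quantum hyperbolic state sums exactly as finite combinations of Borel sums.}
\end{proble}

\section{Quantum data}\label{App}

\noindent{\bf The formal dilogarithm.} From the definition, $\Psi(x;-\h)=\Psi(x;\h)^{-1}$ and
\begin{equation}\label{shift}
\Psi(x;\h)=(1-e^{x+\h/2})\,\Psi(x+\h;\h).
\end{equation}
The inversion formulas for $\Li_2$, $\Li_0$ and the $\Li_{-2l}$ give, for suitable branches,
\begin{equation}\label{inversion}
\Psi(x;\h)\,\Psi(-x;\h)=\exp\Big(-\frac{(x-\pi i)^2}{2\h}-\frac{\pi^2}{6\h}+\frac{\h}{24}\Big).
\end{equation}
The following is a formal version of a classical identity of Euler; compare \cite{GSW}.

\begin{lem}\label{euler}
Up to a constant factor independent of $\h$, and for suitable branches,
$$\Psi(x+\h/2;\h)=\int\exp\Big(-\frac{(p-x-\pi i)^2}{2\h}\Big)\,\Psi(p;\h)^{-1}\,dp,$$
where the formal integral is taken at the non-degenerate critical point $e^p=e^x/(e^x-1)$.
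\end{lem}

\noindent{\it Proof.} Let $k(x)$ be the integral. Translating $p$ by $\h$ and using (\ref{shift}) gives $k(x-\h)=(1-e^x)k(x)$. The left-hand side satisfies the same equation. With principal branches for $|e^x|$ small, the quotient of the two sides is therefore independent of $x$. As $\Re x\to-\infty$, both dilogarithms tend to $1$ coefficient by coefficient, and only the Gaussian integral remains. The general case follows by analytic continuation.\fine

\noindent{\bf Faddeev's dilogarithm.} For $\Re b>0$ and $|\Im x|<\Re(b+1/b)/2$ it is defined by
$$\log\Fad_b(x)=\int_{\mr+i0}\frac{e^{-2ixv}}{4\sinh(bv)\sinh(v/b)}\,\frac{dv}{v}.$$
We use the following standard properties; see the Appendix of \cite{AK}. The function $\Fad_b=\Fad_{1/b}$ extends meromorphically in $x$, and
\begin{equation}\label{fadshift}
\Fad_b(x)=\big(1+e^{\pi ib^2}e^{2\pi bx}\big)\,\Fad_b(x+ib).
\end{equation}
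Note that $e^{\pi ib^2}=-e^{\h_1/2}$. In the strip of definition, $\Fad_b(x)\to1$ as $\Re x\to-\infty$, and $\Fad_b(x)e^{-\pi ix^2}$ tends to a non-zero constant as $\Re x\to+\infty$. Both limits are locally uniform in $b$ and $\Im x$.

\begin{lem}\label{derivative}
Let $b=e^\delta$ and $l\ge1$. Then $\partial_\delta^l\log\Fad_b(x)$ at $\delta=0$ is a finite sum of terms $x^kg(z)$, where $z=e^{2\pi x}$ and $g$ is a polynomial in $z/(1-z)$ without constant term.
\end{lem}

\noindent{\it Proof.} Each derivative in $\delta$ produces at least one factor $v$, which cancels the denominator $v$. So the differentiated integrand at $\delta=0$ is $e^{-2ixv}$ times a finite sum of terms $v^k\theta(v)$. Here $k\ge0$, and $\theta$ is $\pi i$-periodic with poles on $\pi i\,\mz$. For $\Re x<0$, close the contour in the upper half plane. The residue at $v=\pi ij$ is $z^j$ times a polynomial in $x$ and $j$. Finally, for $k\ge0$ the sum $\sum_{j\ge1}j^kz^j=(z\partial_z)^k\frac{z}{1-z}$ is a polynomial in $z/(1-z)$ without constant term. The identity extends to the whole strip by analytic continuation.\fine

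\end{document}
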